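\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\lc}{\lesssim}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Christ--Journ\'e forms with fractal sets of slopes]{Multilinear singular integrals of Christ--Journ\'e type\\ with fractal sets of slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

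\begin{abstract}
The Christ--Journ\'e commutators are averages of multilinear Hilbert transforms over a cube of slopes. We show that Lebesgue measure on the cube can be replaced by any compactly supported measure with power decay near hyperplanes, such as a Cantor measure of arbitrarily small positive dimension on the moment curve. No cancellation between different slopes is needed: the $L^p$ norm of the maximal truncation is an exponentially integrable function of the slope. Hence, for every $n$ and any given inputs, the $n$-linear Hilbert transform lies in $L^p$ for all slopes on a nondegenerate curve outside a set of Hausdorff dimension zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multilinear Hilbert transforms and their averages}
Let $d\ge1$ and $n\ge2$. We call $\ka\in C^1(\R^d\setminus\{0\})$ a \emph{standard kernel} if
\[
|\ka(v)|\le |v|^{-d},\qquad |\nabla\ka(v)|\le|v|^{-d-1},\qquad \int_{r<|v|<R}\ka(v)\,dv=0\quad(0<r<R).
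\]
For a vector of nonzero \emph{slopes} $\al=(\al_1,\dots,\al_n)$ and $f=(f_1,\dots,f_n)$ put
\begin{equation}\label{defT}
T_\al^{r,R}f(x)=\int_{r<|v|<R}\ka(v)\prod_{i=1}^nf_i(x-\al_iv)\,dv,\qquad T^*_\al f=\sup_{0<r<R}|T^{r,R}_\al f|.
\end{equation}
If $d=1$ and $\ka(v)=1/v$, these are the truncations of the $n$-linear Hilbert transform. We work with exponents
\begin{equation}\label{exps}
1<p_1,\dots,p_n\le\infty,\qquad \frac1p=\sum_{i=1}^n\frac1{p_i}\in(0,1).
\end{equation}

If one sets $\al_n=1$ and integrates the remaining slopes over $[0,1]^{n-1}$, one obtains the $d$-commutator of Christ and Journ\'e \cite{CJ} of order $n-1$. Seeger, Smart and Street \cite{SSS} proved that it is bounded for all exponents \eqref{exps}. They also allowed the cube to be replaced by a density with some Besov regularity. Without averaging, the boundedness of the $n$-linear Hilbert transform for general $n$ is a well known conjecture.

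We show that very little averaging is needed. The following is a special case of Theorem \ref{main} and Corollary \ref{exceptional}.

\begin{thm}\label{curvethm}
Let $\al(s)=(s,s^2,\dots,s^{n-1},1)$ and assume \eqref{exps}. Let $\nu$ be a compactly supported probability measure on $\R$ with $\nu(I)\le A|I|^\eps$ for some $A,\eps>0$ and all intervals $I$. There is $c>0$ such that, whenever $\|f_i\|_{p_i}\le1$ for all $i$,
\[
\int\exp\big(c\,\|T^*_{\al(s)}f\|_p\big)\,d\nu(s)\le2.
\]
For given $f_i\in L^{p_i}(\R^d)$, the set of $s\neq0$ with $T^*_{\al(s)}f\notin L^p(\R^d)$ has Hausdorff dimension zero.
\end{thm}

\subsection{Background and historical remarks}

\subsubsection*{Motivation}
Calder\'on's commutator \cite{Ca} is an average of bilinear Hilbert transforms, and this was the reason for introducing the latter. The proofs in \cite{CJ,SSS} do not estimate the individual operators $T_\al$. They use the integration in $\al_i$ to smooth the $i$th input, so the slopes must vary independently and the kernel must have some regularity in each of them. Two questions remain. How small can the set of slopes be? And is the cancellation between different slopes really needed? The application in \cite{SSS} was to Bressan's mixing conjecture, which Bou-Rabee and Cooperman \cite{BC} have since disproved. We do not discuss mixing here.

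\subsubsection*{Previous results}
(i) For $d=1$, $n=2$ and fixed slopes, boundedness is due to Lacey and Thiele \cite{LT}, and for the maximal truncations to Lacey \cite{La}. A bound for $n=3$, slopes $(1,2,3)$ and $p_1=p_2=p_3=3$ was announced in \cite{OA}.

\smallskip
(ii) For general $n$ and fixed slopes, Tao \cite{Tao} improved the trivial bound $O(N)$ for $N$ dyadic scales to $o(N)$. Durcik, Kova\v c and Thiele \cite{DKT} obtained a power saving.

\smallskip
(iii) The closest earlier work is \cite{CJ,SSS}, which treats regular densities of slopes with constants that grow polynomially in $n$. Muscalu \cite{Mu} gave another approach for $d=1$. In \cite{SSS} and \cite{Mu} the finest scale at which the slopes are resolved enters only through a logarithm, and the same feature is essential below.

\smallskip
(iv) For $d=1$, averaging over the sphere of slopes against an odd density produces a rough multilinear singular integral. Such operators were bounded for $L^q$ densities in \cite{GHH,GHHP,DS}, and logarithmic classes of densities are studied in \cite{Cen}. See \cite{LS} for rough averages of triangular Hilbert transforms. All of these averages are absolutely continuous. We know of no earlier result that covers a curve of slopes when $n\ge4$.

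\smallskip
(v) Curved analogues, with $\al_iv$ replaced by monomials of distinct degrees, were treated by Guo, Li and Zhan \cite{GLZ}. They use a smoothing inequality from \cite{KMPWW}, which rests on the degree lowering method of Peluse \cite{Pe} and Peluse--Prendiville \cite{PP}, carried over to the real line in \cite{KMPW}.

\subsection{Towards a more general result}
If the slopes lie on a hyperplane $\{b\cdot\al=0\}$, then all the operators $T_\al$ commute with the modulations $f_i\mapsto e^{2\pi i b_i\xi\cdot x}f_i$. So no input can be smoothed unless its coefficient $b_i$ vanishes. A single $T_\al$ also commutes with certain polynomial modulations of higher degree. We show that these cause no further obstruction: it is enough that the measure of slopes does not concentrate near hyperplanes.

The main step is a single scale smoothing inequality (\S\ref{smoothsec}). Its proof follows the degree lowering scheme of \cite{Pe,PP,KMPW}. The curvature used in those papers is replaced by the dispersion of the slopes, and the dual function is allowed to depend on the slope. The summation over scales uses Journ\'e's Carleson condition \cite{Jo}, as in \cite{CJ,SSS}, together with an argument that preserves the smallness of the Carleson constant.

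We do not prove the conjecture for any fixed slope, since the exceptional set of slopes depends on the inputs. We also do not obtain polynomial growth in $n$, and we ask for more regularity in $v$ than \cite{SSS} does.

\section*{Selected notation}
\begin{itemize}
\item Constants $c,C>0$, and those implied by $\lc$, depend only on $n$, $d$, the exponents, and the numbers $A,\eps,R_0$ in Definition \ref{adm}. They may change from line to line.
\item We write $e(t)=e^{2\pi it}$ and $\al_0=0$. The Hardy--Littlewood maximal operator is $M$, and $\cC$ is complex conjugation. A function is \emph{$1$-bounded} if its modulus is at most $1$.
\item We fix an even $\phi\in C_0^\infty(\R^d)$, supported in the unit ball, with $\phi\ge0$ and $\int\phi=1$. For $l\in\R$ we put $\phi_l=2^{ld}\phi(2^l\cdot)$ and $P_lg=\phi_l*g$. On tuples, $P_l$ acts in each entry.
\item For a sequence $(g_j)_{j\in\Z}$ we put $\fM(g_j)=\sup_{J_1\le J_2}|\sum_{j=J_1}^{J_2}g_j|$. In $\fM_{\ge J}$ and $\fM_{<J}$ only the terms with $j\ge J$, respectively $j<J$, are kept.
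\end{itemize}

\section{Statements of the main results}

\subsection{Admissible measures}
\begin{defn}\label{adm}
A Borel probability measure $\mu$ on $\R^n$ is \emph{admissible} if it is supported in a ball $\{|\al|\le R_0\}$ and there are $A<\infty$ and $0<\eps\le1$ with
\begin{equation}\label{H}
\mu\{\al:|b\cdot\al|\le\delta\}\le A\delta^\eps\qquad\text{for all } b\in S^{n-1},\ \delta>0.
\end{equation}
\end{defn}

In particular, for $\rho>0$,
\begin{equation}\label{sep}
\mu\Big\{\al:\min_{0\le i<j\le n}|\al_i-\al_j|<\rho\Big\}\lc\rho^\eps .
\end{equation}

\begin{example}\label{ex1}
Let $\mu$ be compactly supported in $\{\al_n=1\}$, with $\mu(B(\al,\delta))\lc\delta^{n-2+\eps}$ for all balls. The set in \eqref{H} meets the support in a set covered by $O(\delta^{2-n})$ balls of radius $\delta$, so $\mu$ is admissible. This includes the measure that defines the $d$-commutators.
\end{example}

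\begin{example}\label{ex2}
Call a $C^{n-1}$ curve $s\mapsto\al(s)$ \emph{nondegenerate} if $\al,\al',\dots,\al^{(n-1)}$ are linearly independent at each point. The curve in Theorem \ref{curvethm} is one. A compact parameter interval splits into $O(1)$ pieces, on each of which some derivative of $b\cdot\al(s)$ of order at most $n-1$ is bounded away from zero, uniformly in $b\in S^{n-1}$. By Rolle's theorem and the usual sublevel set estimate, $\{s:|b\cdot\al(s)|\le\delta\}$ is covered by $O(1)$ intervals of length $O(\delta^{1/(n-1)})$. So the image of any measure $\nu$ as in Theorem \ref{curvethm} is admissible.
\end{example}

\subsection{The main estimate}
From now on the kernel in \eqref{defT} may depend on the slope. We assume only that $\ka(\al,v)$ is Borel and that each $\ka(\al,\cdot)$ is a standard kernel.

\begin{thm}\label{main}
Let $\mu$ be admissible and assume \eqref{exps}. If $\|f_i\|_{p_i}\le1$ for all $i$, then
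\begin{equation}\label{mainest}
\int\exp\big(c\,\|T_\al^*f\|_p\big)\,d\mu(\al)\le2 .
\end{equation}
Moreover, for $\mu$-almost every $\al$, the limit of $T^{r,R}_\al f(x)$ as $r\to0$ and $R\to\infty$ exists for almost every $x$.
\end{thm}

\subsection{Multilinear forms and exceptional slopes}
\begin{cor}\label{forms}
Let $\mu$ be admissible and $0\ne\gamma\in L\log L(\mu)$. Let $1<p_0,\dots,p_n\le\infty$ with $\sum_{i=0}^n1/p_i=1$. Then the form
\[
\La(f_0,\dots,f_n)=\lim_{\substack{r\to0\\R\to\infty}}\iiint_{r<|v|<R}\gamma(\al)\ka(\al,v)\prod_{i=0}^nf_i(x-\al_iv)\,dv\,dx\,d\mu(\al)
\]
is defined for $f_i\in L^{p_i}(\R^d)$, and
\[
|\La(f_0,\dots,f_n)|\lc\int|\gamma|\log\Big(2+\frac{|\gamma|}{\|\gamma\|_{L^1(\mu)}}\Big)d\mu\ \prod_{i=0}^n\|f_i\|_{p_i}.
\]
\end{cor}

\begin{proof}
Choose $a$ with $p_a<\infty$ and replace $x$ by $x+\al_av$. The new slopes $(\al_i-\al_a)_{i\ne a}$ are obtained from $\al$ by an invertible linear map, which preserves admissibility. So we may assume $p_0<\infty$. Now use H\"older's inequality in $x$, Theorem \ref{main}, the inequality $st\le s\log(1+s)+e^t$ for $s,t\ge0$, and dominated convergence.
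\end{proof}

\begin{cor}\label{exceptional}
Fix a standard kernel, exponents \eqref{exps}, and functions $f_i\in L^{p_i}(\R^d)$. Let $E$ be the set of $\al\in(\R\setminus\{0\})^n$ for which $T_\al^*f\notin L^p$, or for which the principal value fails to exist on a set of positive measure. Then
\begin{enumerate}
\item[(i)] $E\cap\{\al_n=1\}$ has Hausdorff dimension at most $n-2$;
\item[(ii)] for every nondegenerate curve, $\{s:\al(s)\in E\}$ has Hausdorff dimension zero.
\end{enumerate}
\end{cor}

\begin{proof}
The set $E$ is Borel, and it is null for every admissible measure. If (i) or (ii) failed, Frostman's lemma \cite{Ma} would give a measure as in Example \ref{ex1} or Example \ref{ex2} that is carried by $E$.
\end{proof}

\subsection{Remarks on sharpness}
The exponential in \eqref{mainest} cannot be replaced by a function of superexponential growth. Take $d=1$, $n=2$, $\ka=1/v$, $(p_1,p_2)=(p,\infty)$, and let $\mu$ be Lebesgue measure on $\{(s,1):0\le s\le1\}$. Let $f_1=\one_{[0,\eta]}$ and $f_2=\one_{[0,1]}$, with $\eta$ small. For $0<s<\eta/2$ and $0\le x\le\eta/2$ we have $|T_{(s,1)}^{\eta,1/2}f(x)|=\log(1/2\eta)$. Thus $\|T^*_\al f\|_p\ge\frac12\log(1/2\eta)\|f_1\|_p$ on a set of slopes of measure $\eta/2$.

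By Corollary \ref{forms}, the average over an arc of length $\eta$ of a fixed compact nondegenerate curve has norm $O(\log(2+1/\eta))$. Removing this logarithm would give the conjectured bound at the center of the arc.

\section{Outline of the proof of boundedness}
Choose a smooth radial $\chi$ supported in $\{1/2\le|v|\le2\}$ with $\sum_j\chi(2^jv)=1$ for $v\ne0$. Put $\ka_j(\al,v)=\ka(\al,v)\chi(2^jv)$, so that $\int\ka_j\,dv=0$. Define
\[
T_{\al,j}f(x)=\int\ka_j(\al,v)\prod_{i=1}^nf_i(x-\al_iv)\,dv,\qquad
T^m_{\al,j}f=T_{\al,j}(P_{j+m}f),\qquad D^k_{\al,j}=T^k_{\al,j}-T^{k-1}_{\al,j}.
\]
The inequalities of Minkowski and H\"older give, for every $\al$,
\begin{equation}\label{trivial}
\|T_{\al,j}f\|_q\lc\prod_i\|f_i\|_{q_i},\qquad \frac1q=\sum_i\frac1{q_i}\le1 .
\end{equation}

\begin{thm}\label{parts}
Assume \eqref{exps}, and let $\mu$ be admissible.
\begin{enumerate}
\item[(I)] For all $|\al|\le R_0$ and integers $m\ge0$,
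\[
\|\fM(T^m_{\al,j}f)\|_p\lc(1+m)\prod_i\|f_i\|_{p_i}.
\]
\item[(II)] For all integers $k\ge1$,
\[
\Big(\int\|\fM(D^k_{\al,j}f)\|_p^p\,d\mu(\al)\Big)^{1/p}\lc2^{-ck}\prod_i\|f_i\|_{p_i}.
\]
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{parts}]
By \eqref{sep} we may assume that no $\al_i$ vanishes. Comparing sharp and smooth truncations, we get
\[
T^*_\al f(x)\lc\fM(T_{\al,j}f)(x)+\sup_{r>0}r^{-d}\int_{|v|\le r}\prod_i|f_i(x-\al_iv)|\,dv .
\]
The last term is at most $C\prod_i(M|f_i|^{p_i/p})^{p/p_i}(x)$, where the factor is read as $\|f_i\|_\infty$ if $p_i=\infty$. Its $L^p$ norm is $O(1)$ because $p>1$. For fixed $j$ and $x$, H\"older's inequality in $v$ shows that $T^m_{\al,j}f(x)\to T_{\al,j}f(x)$ as $m\to\infty$. Hence (I) gives, for each $m\ge0$,
\[
\|T^*_\al f\|_p\le C_1\Big(1+m+\sum_{k>m}\|\fM(D^k_{\al,j}f)\|_p\Big).
\]
By (II) and Chebyshev's inequality, $\mu\{\al:\|T^*_\al f\|_p>C_1(2+m)\}\lc2^{-cm}$. This proves \eqref{mainest}.

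The integral over $|v|>1$ converges absolutely by H\"older's inequality, since $p<\infty$. The limit as $r\to0$ is a local question. For it we may assume that the $f_i$ have compact support, and hence that all $p_i$ are finite. The limit exists for $f_i\in C_0^\infty$ by the cancellation of $\ka$. It therefore exists in general, by density and the maximal inequality in $L^p(dx\,d\mu)$ that \eqref{mainest} implies.
\end{proof}

In proving Theorem \ref{parts} we restrict $j$ to a finite interval. The bounds do not depend on this interval, so monotone convergence removes the restriction. Sections \ref{smoothsec}--\ref{carlsec} establish a local estimate for bounded inputs. Sections \ref{partI} and \ref{partII} prove the theorem when exactly one $p_i$ is finite, and \S\ref{interp} gives the remaining exponents.

\section{A smoothing inequality}\label{smoothsec}
A \emph{weight} is a $1$-bounded Borel function $\psi(\al,v)$ that vanishes for $|v|>2$ and is $1$-Lipschitz in $v$. If $\psi$ is a weight, so is $|\psi|$. Put
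\[
A_\al f(x)=\int\psi(\al,v)\prod_{i=1}^nf_i(x-\al_iv)\,dv .
\]

\begin{prop}\label{smoothing}
For every weight, $1\le a\le n$ and $t\ge0$,
\[
\int\!\!\int_{|x|\le1}\big|A_\al(f_1,\dots,(I-P_t)f_a,\dots,f_n)(x)\big|\,dx\,d\mu(\al)\lc2^{-ct}\prod_i\|f_i\|_\infty .
\]
\end{prop}

\subsection{Gowers norms}
Let $\Delta_hF(y)=F(y+h)\overline{F(y)}$ for $h\in\R^d$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_r}$ for $h\in(\R^d)^r$. For bounded, compactly supported $F$ put
\[
\|F\|_{U^s}^{2^s}=\int_{(\R^d)^s}\int_{\R^d}\Delta_hF(y)\,dy\,dh .
\]
Then $\|F\|_{U^1}=|\int F|$ and $\|F\|_{U^2}=\|\widehat F\|_4$. For $s\ge2$ the norm is invariant under modulation. We use the Gowers--Cauchy--Schwarz inequality \cite{Go} and the following box inequality, which is $r$ applications of Cauchy--Schwarz. Let each $h_i$ range over a fixed ball, and let $b_i(h)$ be $1$-bounded and independent of $h_i$. Then
\begin{equation}\label{box}
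\Big|\int\Phi(h)\prod_{i=1}^rb_i(h)\,dh\Big|^{2^r}\lc\iint\prod_{\om\in\{0,1\}^r}\cC^{|\om|}\Phi(h^\om)\,dh^0\,dh^1,
\end{equation}
where $h^\om=(h_1^{\om_1},\dots,h_r^{\om_r})$. The right side is nonnegative.

In the next three lemmas all functions of one variable in $\R^d$ are $1$-bounded and supported in a fixed ball $B$ centered at the origin. The lemmas are standard (compare \cite{PP,KMPW}), and we prove them in the form that we need.

\begin{lemma}\label{neumann}
Let $\ell_i(x,v)=\sigma_ix+\tau_iv$ for $0\le i\le s$, where $s\ge1$ and the real coefficients are $O(1)$. Suppose that $|\sigma_i\tau_j-\sigma_j\tau_i|\ge\rho$ for $i\ne j$, with $0<\rho\le1$. Then
\[
\Big|\iint\prod_{i=0}^sg_i(\ell_i(x,v))\,dx\,dv\Big|\lc\rho^{-C}\|g_0\|_{U^s}.
\]
\end{lemma}

\begin{proof}
For $s=1$ this is a change of variables. For $s>1$ use $\ell_s$ and $\ell_0$ as coordinates, and apply Cauchy--Schwarz in the first of them. This removes $g_s$. The square of the integral is at most
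\[
C\rho^{-C}\int\Big|\iint\prod_{i=0}^{s-1}(\Delta_{\beta_ih}g_i)(\ell_i(x,v))\,dx\,dv\Big|\,dh
\]
for some real $\beta_i$ with $\beta_0=1$. By induction and H\"older's inequality this is $\lc\rho^{-C}\int_{2B}\|\Delta_hg_0\|_{U^{s-1}}dh\lc\rho^{-C}\|g_0\|^2_{U^s}$.
\end{proof}

\begin{lemma}\label{interchange}
Let $F=\int F_z\,d\nu(z)$, where $\nu\ge0$ has mass $O(1)$. Let $r\ge1$, and let $H\subset(2B)^r$ and $\varphi:H\to\R^d$ be measurable. Write $\square H$ for the set of $(h^0,h^1)$ with $h^\om\in H$ for all $\om$, and put $\partial\varphi=\sum_\om(-1)^{|\om|}\varphi(h^\om)$. Then
\[
\Big(\int_H\Big|\int\Delta_hF(y)e(\varphi(h)\cdot y)\,dy\Big|dh\Big)^{2^r}\lc\int_{\square H}\Big|\iint\Delta_{h^0-h^1}F_z(y)\,e(\partial\varphi\cdot y)\,d\nu(z)\,dy\Big|\,dh^0dh^1 .
\]
\end{lemma}

\begin{proof}
Remove the inner absolute value on the left with a unimodular factor $\sigma(h)$. One factor of $\Delta_hF(y)$ is $F(y+h_1+\dots+h_r)$, and we expand it as an integral in $z$. For fixed $y\in B$, each of the other factors is independent of some $h_i$. For fixed $(y,z)$ apply \eqref{box} to
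\[
\Phi(h)=\one_H(h)\sigma(h)e(\varphi(h)\cdot y)F_z(y+h_1+\dots+h_r),
\]
and then use H\"older's inequality in $(y,z)$. By positivity we may extend the $y$-integral to $\R^d$. Now translate $y$ by $h_1^1+\dots+h_r^1$, and move the absolute value inside the integral over $(h^0,h^1)$.
\end{proof}

\begin{lemma}\label{lowrank}
Let $r\ge1$, and let $\varphi_i:(2B)^r\to\R^d$ be measurable and independent of $h_i$. Then
\[
\int_{(2B)^r}\Big|\int\Delta_hF(y)\,e\Big(\sum_{i=1}^r\varphi_i(h)\cdot y\Big)dy\Big|^2dh\lc\|F\|_{U^{r+1}}^2 .
\]
\end{lemma}

\begin{proof}
The left side equals $\iiint\Delta_h(\Delta_uF)(y)\prod_ie(\varphi_i(h)\cdot u)\,dh\,dy\,du$. For fixed $(y,u)$ apply \eqref{box} to $\Phi(h)=\Delta_uF(y+h_1+\dots+h_r)$. As in the last proof, the $2^r$th power of the left side is
\[
\lc\iiint\Delta_h\Delta_uF(y)\prod_{i=1}^rw(h_i)\,dh\,du\,dy,\qquad w=\one_{2B}*\one_{2B}.
\]
Since $\widehat w$ is integrable, this is a superposition of Gowers inner products of modulated copies of $F$. Each of them is at most $\|F\|_{U^{r+1}}^{2^{r+1}}$ in modulus, because $r+1\ge2$.
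\end{proof}

\subsection{Degree lowering}
Let $0\le m\le n$ and $\xi=(\xi_{m+1},\dots,\xi_n)\in(\R^d)^{n-m}$. Consider
\[
\La_m(f_0,\dots,f_m;\xi)=\iiint f_0(\al,x)\prod_{i=1}^mf_i(x-\al_iv)\,e\Big(\sum_{i>m}\al_i\xi_i\cdot v\Big)\psi(\al,v)\,dv\,dx\,d\mu(\al).
\]
Here $\psi$ is any weight and all the $f_i$ are $1$-bounded. The function $f_0$ may depend on $\al$, and it vanishes for $|x|>1$. Only the values of $f_1,\dots,f_m$ on $B=\{|y|\le1+2R_0\}$ matter.

\begin{lemma}\label{lowering}
Suppose that $|\La_m(f_0,\dots,f_m;\xi)|\ge\delta$, where $0<\delta\le1/2$. Then:
\begin{enumerate}
\item[(a$_m$)] $|\xi|\le\delta^{-C}$;
\item[(b$_m$)] if $m\ge1$, there is $\xi_m\in\R^d$ such that, with $\tilde f_0(\al,x)=f_0(\al,x)e(-\xi_m\cdot x)$,
\[
|\La_{m-1}(\tilde f_0,f_1,\dots,f_{m-1};\xi_m,\xi)|\ge\delta^C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\delta\le1/2$, we absorb multiplicative constants into powers of $\delta$. Clearly (a$_{m-1}$) and (b$_m$) together imply (a$_m$). So it suffices to prove (a$_0$), and to deduce (b$_m$) from (a$_{m-1}$).

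\smallskip
\emph{Step 1: proof of {\rm(a$_0$)}.} Put $\theta_\al=\sum_i\al_i\xi_i\in\R^d$. One coordinate of $\theta_\al$ has the form $b\cdot\al$ with $|b|\ge d^{-1/2}|\xi|$. So \eqref{H} gives $\mu\{|\theta_\al|\le|\xi|^{1/2}\}\lc|\xi|^{-\eps/2}$. Integrating by parts in $v$, we get
\[
\delta\lc\int\min(1,|\theta_\al|^{-1})\,d\mu\lc|\xi|^{-\eps/2}.
\]

\smallskip
\emph{Step 2: the dual function.} Let $m\ge1$ and assume (a$_{m-1}$). Substituting $y=x-\al_mv$, we can write $\La_m=\int F(y)f_m(y)\,dy$, where $F=\int F_z\,d\nu(z)$ and
\begin{gather*}
z=(\al,v),\qquad d\nu(z)=|\psi(\al,v)|\,dv\,d\mu(\al),\\
F_z(y)=u(z)\,f_0(\al,y+\al_mv)\prod_{i=1}^{m-1}f_i(y+(\al_m-\al_i)v).
\end{gather*}
The factor $u(z)$ is unimodular and does not depend on $y$. The function $F$ is $O(1)$ and is supported in $B$. By Cauchy--Schwarz,
\[
\delta^2\lc\|F\|_2^2=\La_m(f_0,\dots,f_{m-1},\overline F;\xi).
\]
In the last expression, the slopes in the set \eqref{sep} contribute $O(\rho^\eps)$. We discard them by taking $\rho=\delta^C$. For each remaining slope apply Lemma \ref{neumann} to the $m+2$ linear forms $x-\al_mv$, $\ x-\al_iv$ $(0\le i<m)$, and $v$. This gives $\|F\|_{U^{m+1}}\ge\delta^C$.

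\smallskip
\emph{Step 3: if $3\le s\le m+1$ and $\|F\|_{U^s}\ge\delta^C$, then $\|F\|_{U^{s-1}}\ge\delta^{C'}$.} Let $r=s-2\ge1$. We have $\|F\|_{U^s}^{2^s}=\int\|\Delta_hF\|_{U^2}^4\,dh$ and $\|G\|_{U^2}^4\le\|\widehat G\|_\infty^2\|G\|_2^2$. Hence there are $\eta\ge\delta^C$, a set $H\subset(2B)^r$ with $|H|\ge\delta^C$, and a measurable $\varphi$ such that
\begin{equation}\label{corr}
\Big|\int\Delta_hF(y)e(\varphi(h)\cdot y)\,dy\Big|\ge\eta\qquad(h\in H).
\end{equation}
By Lemma \ref{interchange}, on a subset of $\square H$ of measure at least $\delta^C$ we have
\[
\Big|\iint\Delta_{h^0-h^1}F_z(y)\,e(\partial\varphi\cdot y)\,d\nu(z)\,dy\Big|\ge\delta^C .
\]
The differencing removes $u(z)$. Return to the variable $x=y+\al_mv$. The last integral is then a form $\La_{m-1}$ with weight $|\psi|$, with functions
\[
e(\partial\varphi\cdot x)\,\Delta_{h^0-h^1}f_0(\al,x),\qquad \Delta_{h^0-h^1}f_i\quad(1\le i<m),
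\]
and with frequency vector $(-\partial\varphi,0,\dots,0)$. By (a$_{m-1}$), $|\partial\varphi|\le\delta^{-C}$ on this subset.

Cover the ball of radius $\delta^{-C}$ by at most $\delta^{-C'}$ balls of radius $c\eta$. By pigeonholing and Fubini's theorem, we find a center $\zeta$, a value of $h^1$, and a set $H'\subset H$ with $|H'|\ge\delta^C$, such that $(h^0,h^1)\in\square H$ and $|\partial\varphi-\zeta|\le c\eta$ for $h^0\in H'$. Extend $\varphi$ by zero. For $\om\ne0$ the term $\varphi(h^\om)$ is independent of some $h_i^0$. Therefore
\[
\Big|\varphi(h)-\sum_{i=1}^r\varphi_i(h)\Big|\le c\eta\qquad(h\in H'),
\]
with $\varphi_i$ independent of $h_i$. If $c$ is small, \eqref{corr} holds on $H'$ with $\sum_i\varphi_i$ in place of $\varphi$ and $\eta/2$ in place of $\eta$. Lemma \ref{lowrank} now gives the claim.

\smallskip
\emph{Step 4: conclusion.} After $m-1$ applications of Step 3 we have $\|F\|_{U^2}\ge\delta^C$. So $|\widehat F(\xi_m)|\ge\delta^C$ for some $\xi_m$. Since $\widehat F(\xi_m)=\La_{m-1}(\tilde f_0,f_1,\dots,f_{m-1};\xi_m,\xi)$, this is (b$_m$).
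\end{proof}

\subsection{Proof of Proposition \ref{smoothing}}
By symmetry take $a=1$. Normalize so that $\|f_1\|_\infty\le1/2$ and the other inputs are $1$-bounded, and put $g=(I-P_t)f_1$. The quantity to be estimated equals $\La_n(f_0,g,f_2,\dots,f_n)$ for a suitable $f_0(\al,x)$. Suppose that it is at least $\delta\in(0,1/2]$. Applying (b$_n$), \dots, (b$_2$) and then (a$_1$), we obtain
\[
|\La_1(\tilde f_0,g;\xi)|\ge\delta^C,\qquad|\xi|\le\delta^{-C}.
\]
The function $W_\al(v)=\psi(\al,v)e(\sum_{i>1}\al_i\xi_i\cdot v)$ has Lipschitz constant at most $\delta^{-C}$, and
\[
\int g(x-\al_1v)W_\al(v)\,dv=\iint f_1(x-\al_1v)\big[W_\al(v)-W_\al(v-y/\al_1)\big]\phi_t(y)\,dy\,dv .
\]
Using \eqref{H} as in Step 1, we conclude that
\[
\delta^C\lc\int\min\Big(1,\frac{\delta^{-C}2^{-t}}{|\al_1|}\Big)d\mu\lc(\delta^{-C}2^{-t})^{\eps/2}.
\]
Thus $\delta\lc2^{-ct}$. \qed

\section{Basic $L^2$ estimates}
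\begin{lemma}\label{Ltwo}
Let $a\ne b$, $j\in\Z$ and $t\ge0$. Put $U_\al=T_{\al,j}(f_1,\dots,(I-P_{j+t})f_a,\dots,f_n)$. Then
\begin{align}
\int\|U_\al\|_1\,d\mu&\lc2^{-ct}\|f_a\|_2\|f_b\|_2\prod_{i\ne a,b}\|f_i\|_\infty,\label{S1}\\
\int\|U_\al\|_2^2\,d\mu&\lc2^{-ct}\|f_a\|_2^2\prod_{i\ne a}\|f_i\|^2_\infty.\label{S2}
\end{align}
\end{lemma}

\begin{proof}
By scaling take $j=0$. Then $\ka_0$ is a bounded multiple of a weight. The values of $U_\al$ on a unit ball $B_1$ depend only on the inputs on a fixed dilate $B_1^*$. It suffices to prove both estimates with the left sides taken over $B_1$ and the right sides over $B_1^*$; one then sums over a covering by unit balls. Normalize the norms on the right to be $1$.

For \eqref{S1}, the slopes in the set \eqref{sep} contribute $O(\rho^\eps)$, by \eqref{trivial}. For the other slopes, the change of variables $(x,v)\mapsto(x-\al_av,x-\al_bv)$ gives
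\[
\|U_\al\|_{L^1(B_1)}\lc\rho^{-d}\|f_a\|_{L^1(B_1^*)}\|f_b\|_{L^1(B_1^*)}.
\]
Split $f_a$ and $f_b$ at height $\lambda\ge1$. The large parts have $L^1$ norm at most $1/\lambda$, and Proposition \ref{smoothing} applies to the bounded parts. The total is
\[
\lc\rho^\eps+\rho^{-d}\lambda^{-1}+\lambda^22^{-ct}.
\]
Choosing $\lambda=2^{ct/4}$ and $\rho=\lambda^{-1/(2d)}$ proves \eqref{S1}.

For \eqref{S2}, Cauchy--Schwarz in $v$ shows that $|U_\al|\lc\rho^{-d/2}$ on $B_1$ when $|\al_a|\ge\rho$. Together with \eqref{trivial} this gives
\[
\int\|U_\al\|^2_{L^2(B_1)}d\mu\lc\rho^\eps+\rho^{-d/2}\int\|U_\al\|_{L^1(B_1)}d\mu .
\]
Apply the local form of \eqref{S1}, and take $\rho$ to be a small power of $2^{-t}$.
\end{proof}

\section{Almost orthogonality and the Carleson condition}\label{carlsec}
\begin{lemma}\label{ortho}
Let $l=j+k$ with $k$ fixed, and put
\[
X^2=\sum_j\|G_j\|_2^2,\qquad Y^2=\sum_j2^{-4l}\|\nabla^2G_j\|_2^2 .
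\]
Then $\|\fM(2^{-l}\partial_\nu G_j)\|_2\lc(XY)^{1/2}$ for $1\le\nu\le d$.
\end{lemma}

\begin{proof}
Let $\Pi_s$ be smooth Littlewood--Paley projections onto frequencies $|\xi|\approx2^s$ that sum to the identity. Put $g_{j,s}=\Pi_{l+s}(2^{-l}\partial_\nu G_j)$. Fix $s$ and split the indices $j$ into $O(1)$ residue classes. Within a class, every partial sum of the $g_{j,s}$ is a difference of two smooth frequency truncations of the full sum. It is therefore dominated by $M$ of the full sum. By orthogonality,
\[
\|\fM(g_{j,s})\|_2\lc\Big(\sum_j\|g_{j,s}\|_2^2\Big)^{1/2}\lc\min(2^sX,2^{-s}Y).
\]
Now sum in $s$.
\end{proof}

\begin{prop}\label{carleson}
Let $Q$ be a cube of side $2^{-J}$, and let $f_1,\dots,f_n$ be $1$-bounded. For $k\ge1$, $m\ge0$ and $|\al|\le R_0$,
\begin{gather}
\int\!\!\int_Q\fM_{\ge J}(D^k_{\al,j}f)\,dx\,d\mu(\al)\lc2^{-ck}|Q|,\label{C1}\\
\int_Q\fM_{\ge J}(T^m_{\al,j}f)\,dx\lc(1+m)|Q|.\label{C2}
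\end{gather}
\end{prop}

\begin{proof}
Only the values of the inputs on a fixed dilate of $Q$ matter. So we may assume that $\|f_i\|_q^q\lc|Q|$ for all finite $q$.

Put $\vartheta_\nu(x)=x_\nu\int_{1/2}^1t^{d-1}\phi(tx)\,dt$. These functions are odd, smooth and compactly supported, and $\phi_0-\phi_{-1}=\sum_\nu\partial_\nu\vartheta_\nu$. Let $R_l^\nu$ be convolution with $2^{ld}\vartheta_\nu(2^l\cdot)$. Then
\[
P_l-P_{l-1}=2^{-l}\sum_\nu\partial_\nu R_l^\nu .
\]
Let $l=j+k$. Telescope $D^k_{\al,j}f$ one entry at a time, and use the product rule to move $\partial_\nu$ off the differenced entry. This writes $D^k_{\al,j}f$ as a signed sum of $O(1)$ terms of the two forms
\[
2^{-l}\partial_\nu G_j,\qquad H_j .
\]
Here $G_j=T_{\al,j}(u_1,\dots,u_n)$, where $u_a=R^\nu_lf_a$ for one index $a$, and $u_i$ is $P_lf_i$ or $P_{l-1}f_i$ for $i\ne a$. The function $H_j$ is the same expression with $u_b$ replaced by $2^{-l}\partial_\nu u_b$ for one index $b\ne a$.

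The kernels of $R^\nu_l$ and $2^{-l}\partial_\nu P_l$ have integral zero. So Plancherel's theorem, \eqref{trivial} and the product rule give, for every $\al$,
\begin{equation}\label{nogain}
\sum_j\|H_j\|_1+\sum_j\|G_j\|_2^2+\sum_j2^{-4l}\|\nabla^2G_j\|_2^2\lc|Q| .
\end{equation}
To gain a power of $2^{-k}$, write $u_a=(I-P_{j+k/2})u_a+P_{j+k/2}u_a$. For the first part use Lemma \ref{Ltwo} with $t=k/2$. For the second part use \eqref{trivial} and
\[
\sum_j\|P_{j+k/2}R^\nu_{j+k}f_a\|_2^2\lc2^{-k}\|f_a\|_2^2,
\]
which follows from $|\widehat{\vartheta_\nu}(\xi)|\lc|\xi|$. After Cauchy--Schwarz in $j$ we obtain
\begin{equation}\label{gain}
\int\Big(\sum_j\|H_j\|_1+\sum_j\|G_j\|_2^2\Big)d\mu(\al)\lc2^{-ck}|Q| .
\end{equation}
We have $\fM(H_j)\le\sum_j|H_j|$ and $\int_Q|g|\le|Q|^{1/2}\|g\|_2$. Thus \eqref{nogain}, \eqref{gain} and Lemma \ref{ortho} imply \eqref{C1}. Without \eqref{gain}, the same argument shows that $\int_Q\fM_{\ge J}(D^k_{\al,j}f)\lc|Q|$ for every $\al$.

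For \eqref{C2} it therefore remains to treat $m=0$. The operator $T^0_{\al,j}$ is a multilinear convolution with
\[
k_j(z)=\int\ka_j(\al,v)\prod_i\phi_j(z_i-\al_iv)\,dv,\qquad z\in\R^{nd}.
\]
This kernel is supported in $|z|\lc2^{-j}$, has integral zero, and satisfies $|\partial^\beta k_j|\lc_\beta2^{j(nd+|\beta|)}$. Hence $\sum_jT^0_{\al,j}$ is a Coifman--Meyer operator \cite{CM}, uniformly in $\al$. Up to an error $O(\prod_iMf_i)$, its partial sums are differences of two of its sharp truncations. The maximal truncation of such an operator maps $L^{2n}\times\dots\times L^{2n}$ to $L^2$ \cite{GT}. So $\|\fM(T^0_{\al,j}f)\|_2\lc|Q|^{1/2}$, which finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{parts}: Part I}\label{partI}
In this section and the next we fix $a$ and $1$-bounded functions $f_i$, $i\ne a$, and we take $p_a=p$. As an operator acting on $f_a$, $T^m_{\al,j}$ has the kernel
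\[
K_j(x,y)=\int\ka_j(\al,v)\,\phi_{j+m}(x-\al_av-y)\prod_{i\ne a}P_{j+m}f_i(x-\al_iv)\,dv .
\]
It is supported in $|x-y|\lc2^{-j}$. For every $|\al|\le R_0$ we have
\begin{equation}\label{schur}
\sup_x\int\big(|K_j|+2^{-j-m}|\nabla_xK_j|\big)dy+\sup_y\int\big(|K_j|+2^{-j-m}|\nabla_yK_j|\big)dx\lc1 .
\end{equation}

We follow Journ\'e's argument \cite{Jo}. Let $\mathbf Tg$ be the vector of partial sums $\sum_{j=J_1}^{J_2}T^m_{\al,j}g$, with the $\ell^\infty$ norm. Thus $\|\mathbf Tg\|=\fM(T^m_{\al,j}g)$. Since only finitely many $j$ occur, $\mathbf T$ is bounded on every $L^q$, and the issue is the size of its norm. Let $Q$ be a cube of side $2^{-J}$.

Suppose that $g$ is $1$-bounded. By \eqref{C2}, the terms with $j\ge J$ contribute $O(1+m)$ to the mean oscillation of $\mathbf Tg$ on $Q$. By \eqref{schur}, the terms with $j<J$ contribute
\[
\lc\sum_{j<J}\min(1,2^{j+m-J})\lc1+m .
\]
Next suppose that $g$ is supported in $Q$, with $|g|\le|Q|^{-1}$ and $\int g=0$. The terms with $j\ge J$ are supported in a fixed dilate of $Q$, so they contribute $O(1+m)$ to $\int\|\mathbf Tg\|$, by \eqref{C2}. The terms with $j<J$ contribute the same sum as before, by \eqref{schur} and the cancellation of $g$.

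Consequently the sublinear operator
\[
g\mapsto(\mathbf Tg)^\#(x)=\sup_{Q\ni x}\ \inf_{\mathbf c}\frac1{|Q|}\int_Q\|\mathbf Tg-\mathbf c\|
\]
maps $L^\infty$ to $L^\infty$ and $H^1$ to $L^{1,\infty}$, with norm $O(1+m)$. By real interpolation \cite{FRS} it has norm $O(1+m)$ on $L^p$ for $1<p<\infty$. The Fefferman--Stein inequality \cite{FS}, applied to the function $\|\mathbf Tg\|$, gives (I) for these exponents. Taking differences, we also get
\begin{equation}\label{unif}
\|\fM(D^k_{\al,j}f)\|_p\lc k\|f_a\|_p,\qquad 1<p<\infty,\quad|\al|\le R_0 .
\end{equation}

\section{Proof of Theorem \ref{parts}: Part II}\label{partII}
The argument of \S\ref{partI} loses the small factor in \eqref{C1}, because the kernels are not small. We recover it with a Calder\'on--Zygmund decomposition at a small height. Write $S_{\al,j}g$ for $D^k_{\al,j}f$ with $f_a=g$. By the Marcinkiewicz theorem in its restricted type form, it suffices to prove, for each $1<p<\infty$, that
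\begin{equation}\label{restricted}
\int\|\fM(S_{\al,j}g)\|_p^p\,d\mu(\al)\lc2^{-ck}|E|\qquad\text{if }|g|\le\one_E,\ |E|<\infty.
\end{equation}

Let $\rho,\tau\in(0,1)$ be parameters. By \eqref{unif} and \eqref{H}, the slopes with $|\al_a|<\rho$ contribute $O(\rho^\eps k^p|E|)$. For the other slopes, the formula for $K_j$ shows that the kernel $L_j$ of $S_{\al,j}$ satisfies
\begin{equation}\label{pointwise}
|L_j(x,y)|+2^{-j-k}|\nabla_yL_j(x,y)|\lc\rho^{-d}2^{jd}\one_{\{|x-y|\le C2^{-j}\}} .
\end{equation}
The open set $\Omega=\{M\one_E>\tau\}$ contains $E$ up to a null set, and $|\Omega|\lc|E|/\tau$. Decompose it into dyadic Whitney cubes $Q$, with side lengths $\ell(Q)\approx\dist(Q,\Omega^c)$. Define $J(x)$ by $2^{-J(x)}=\ell(Q)$ for $x\in Q$, and put $J(x)=\infty$ off $\Omega$. Then $\fM\le\fM_{\ge J(x)}+\fM_{<J(x)}$.

\subsection{The small scales}
Fix a Whitney cube $Q$, and consider $\fM_{\ge J(x)}(S_{\al,j}g)$ on the probability space given by $d\mu\,dx/|Q|$, $x\in Q$. Its $L^1$ norm is $O(2^{-ck})$, by \eqref{C1}. Its $L^{2p}$ norm is $O(k)$, by \eqref{unif} applied to the restriction of $g$ to a dilate of $Q$. Use H\"older's inequality and sum over $Q$. For some $c_1>0$ this gives
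\begin{equation}\label{small}
\iint\big(\fM_{\ge J(x)}(S_{\al,j}g)\big)^p\,dx\,d\mu\lc k^p2^{-c_1k}\tau^{-1}|E| .
\end{equation}

\subsection{The large scales}
Fix $\al$ with $|\al_a|\ge\rho$. Write $g=g_0+\sum_Qb_Q$, where $g_0$ equals the mean of $g$ on each $Q$ and vanishes off $\Omega$. A fixed dilate of each $Q$ meets $\Omega^c$. Hence
\[
|g_0|\lc\tau,\qquad\|g_0\|_1\le|E|,\qquad\|b_Q\|_1\lc\tau|Q|,\qquad\int b_Q=0 .
\]
By \eqref{unif}, $\|\fM(S_{\al,j}g_0)\|_p^p\lc k^p\tau^{p-1}|E|$.

Suppose that $j<J(x)$ and $S_{\al,j}b_Q(x)\ne0$. Then $x$ is within $O(2^{-j})$ of both $Q$ and $\Omega^c$, so $\ell(Q)\lc2^{-j}$. With $x_Q$ the center of $Q$, \eqref{pointwise} gives
\[
|S_{\al,j}b_Q(x)|\lc\rho^{-d}\tau|Q|\min(1,2^{j+k}\ell(Q))\,2^{jd}\one_{\{|x-x_Q|\le C2^{-j}\}} .
\]
The sum of $\min(1,2^{j+k}\ell(Q))$ over all $j$ with $2^j\ell(Q)\lc1$ is $O(k)$. Therefore, for $h\ge0$ with $\|h\|_{p'}=1$,
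\[
\int h(x)\sum_{j<J(x)}\sum_Q|S_{\al,j}b_Q(x)|\,dx\lc\rho^{-d}k\tau\sum_Q|Q|\inf_QMh\lc\rho^{-d}k\tau|\Omega|^{1/p}.
\]
Combining the two parts, we obtain
\begin{equation}\label{large}
\big\|\fM_{<J(x)}(S_{\al,j}g)\big\|_p^p\lc\rho^{-dp}k^p\tau^{p-1}|E| .
\end{equation}

\subsection{Conclusion}
By \eqref{small} and \eqref{large}, the left side of \eqref{restricted} is
\[
\lc k^p\big(\rho^\eps+2^{-c_1k}\tau^{-1}+\rho^{-dp}\tau^{p-1}\big)|E| .
\]
Choose $\tau=2^{-c_1k/2}$ and $\rho=\tau^{1/(2dp')}$. This proves \eqref{restricted}, and hence (II) when only $p_a$ is finite.

\section{Interpolation}\label{interp}
Fix $1<p<\infty$. The vectors of partial sums in (I) and (II) define multilinear maps into the Banach spaces $L^p(dx;\ell^\infty)$ and $L^p(dx\,d\mu;\ell^\infty)$, respectively. Sections \ref{partI} and \ref{partII} give the stated bounds when $(1/p_1,\dots,1/p_n)$ is a vertex of the simplex
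\[
\Big\{t\in[0,1)^n:\ \sum_it_i=1/p\Big\}.
\]
By multilinear complex interpolation with a fixed target space \cite[Theorems 4.4.1 and 5.1.1]{BL}, the set of points at which a given bound holds is convex. So both estimates hold on the whole simplex. This completes the proof of Theorem \ref{parts}, and with it the proof of Theorem \ref{main}. \qed

\end{document}
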